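\documentclass[10pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathcal{C}}}
\def\A{{\mathcal{A}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lk}{Lk}

\title{Krull dimension over $\Z^n$-free and $\R^n$-free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\newtheorem{example}{Example}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\begin{abstract}
Let $G$ be a finitely generated non-abelian group acting freely on a $\Z^n$-tree or, more generally, on an $\R^n$-tree. We prove that the affine space $G^m$ has finite Krull dimension in the Zariski topology, and that this dimension is exponentially large: it lies between $2^{m+1}-2$ and $2^{O(m^6\log m)}$. For free groups and limit groups finiteness is a theorem of Louder, but both estimates appear to be new even when $G$ is free. The upper estimate comes from an explicit bound, in terms of $n$ and the first Betti number, on the length of a chain of proper epimorphisms of $\R^n$-free groups.
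\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{se:intro}

The study of groups acting freely on $\Lambda$-trees, or {\em $\Lambda$-free groups}, grew out of R.~Lyndon's length functions \cite{Lyndon} and the work of J.~Morgan and P.~Shalen on degenerations of hyperbolic structures \cite{MS}. R.~Alperin and H.~Bass \cite{AB} asked for a description of these groups. For $\Lambda=\R$ it is given by Rips' Theorem, and for the lexicographically ordered groups $\Z^n$ and $\R^n$ by the work of Bass \cite{Bass} and V.~Guirardel \cite{Gui}: a finitely generated example is built from free abelian groups by finitely many rounds of amalgamation and HNN extension. O.~Kharlampovich, A.~Myasnikov and D.~Serbin showed that every finitely generated $\Z^n$-free group has a finitely generated regular completion \cite{KMS12}, and that every finitely presented $\Lambda$-free group is $\R^n$-free for some $n$ \cite{KMS09}.

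\smallskip

Much of the interest in these groups comes from equations. Solution sets of systems of equations in $m$ unknowns over a group $G$ define the Zariski topology on $G^m$ \cite{BMR}. When $G$ is free, the coordinate groups of irreducible algebraic sets are limit groups \cite{KM98,Sela}, and limit groups are $\Z^n$-free. A proper inclusion of algebraic sets gives a proper epimorphism of coordinate groups. So the dimension theory of $G^m$ depends on how such groups map onto one another. The structure theorems do not settle this, because an epimorphism need not respect any splitting. One is led to the following questions.
\begin{itemize}
\item Is the length of a chain of proper epimorphisms of $\Z^n$-free groups bounded in terms of $n$ and the number of generators?
\item Is the Krull dimension $\dim G^m$ finite for every finitely generated $\Z^n$-free group $G$?
\item How fast does $\dim G^m$ grow with $m$? Is the growth polynomial, as it is over a field?
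\end{itemize}
Answering a question of Z.~Sela, L.~Louder \cite{Louder} proved that chains of proper epimorphisms of limit groups of a given rank have bounded length. This answers the second question when $G$ is free or a limit group. As far as we know, the first two questions were otherwise open, and neither a singly exponential upper bound nor a superpolynomial lower bound was known for free $G$.

\smallskip

We answer the first two questions positively and show that the growth is not polynomial. The main results are the following.

\smallskip

{\bf Theorem \ref{th:dimension}.} {\em Let $G$ be a finitely generated non-abelian $\R^n$-free group. There is a constant $C=C(G)$ such that for all $m\geqslant1$
$$2^{m+1}-2\ \leqslant\ \dim G^m\ \leqslant\ (m+1)^{Cm^6}.$$}

{\bf Corollary \ref{co:Rn}.} {\em Let $G_0\to G_1\to\cdots\to G_N$ be proper epimorphisms of finitely generated $\R^n$-free groups, and let $b\geqslant\max\{2,b_1(G_0)\}$. Then $N\leqslant b^{3b^6}(2n+1)^{b^4}+b$.}

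\smallskip

Theorem \ref{th:dimension} applies to all finitely generated non-abelian $\Z^n$-free groups and, by \cite{KMS09}, to all finitely presented non-abelian $\Lambda$-free groups. We also obtain an independent proof of Louder's theorem with explicit bounds (Corollary \ref{co:limit}). We do not determine the exact order of $\log\dim G^m$, and we expect the exponent $6$ to be far from optimal.

\smallskip

The lower bound is a short construction, which shows that one more unknown at least doubles the dimension. For the upper bound we give each group an integer {\em weight}, built from its Euler characteristic and the ranks of its abelian subgroups. The weight is bounded in terms of the first Betti number, but it can go up under an epimorphism. The key fact (Theorem \ref{th:injective}) is that it must go down under a proper epimorphism that is injective on the non-abelian vertex groups of a suitable splitting. From this we deduce that in every long chain of constant weight some step factors through a group of larger weight, and we iterate.

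Two ideas here come from earlier work. Inserting auxiliary groups into a chain in order to make splittings compatible is the strategy of \cite{Louder}. Proving injectivity by showing that a module has no torsion over a division ring is due to A.~Jaikin-Zapirain \cite{JZ}. For free groups, Theorem \ref{th:injective} is close to results of A.~Duncan and J.~Howie \cite{DH} and of Louder and H.~Wilton \cite{LW}.

\section{Preliminaries}
\label{se:prelim}

We use Bass--Serre theory freely, and refer to \cite{Chiswell} for $\Lambda$-trees. An epimorphism is {\em proper} if it is not injective. We write $b_1$ for the first rational Betti number and $\chi$ for the Euler characteristic. Maximal abelian subgroups are always understood to be non-trivial.

\subsection{$\R^n$-free groups and algebraic sets}
\label{subs:algebraic}

A group is {\em CSA} if its maximal abelian subgroups are malnormal. In such a group distinct maximal abelian subgroups meet trivially. Every $\Z^n$-free group is $\R^n$-free, by extension of scalars. In the next statement the case $n=1$ is Rips' Theorem, and relative hyperbolicity relies on \cite{Dahmani}.

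\begin{theorem}\cite{Gui}
\label{th:guirardel}
A finitely generated $\R^n$-free group $G$ is torsion-free, CSA, and hyperbolic relative to finitely generated abelian subgroups. Suppose that $G$ is freely indecomposable. If $n=1$, then $G$ is free abelian or a closed surface group. If $n>1$, then $G$ is the fundamental group of a finite graph of groups with cyclic edge groups and finitely generated $\R^{n-1}$-free vertex groups.
\end{theorem}

Let $G[X]=G*F(x_1,\ldots,x_m)$. The solution set in $G^m$ of a system of equations $S\subseteq G[X]$ is an {\em algebraic set}. The {\em coordinate group} of an algebraic set is the quotient of $G[X]$ by all words that vanish on it. The {\em Krull dimension} $\dim G^m$ is the supremum of the lengths $N$ of chains $Y_0\supsetneq Y_1\supsetneq\cdots\supsetneq Y_N$ of irreducible algebraic sets. Such chains correspond to chains of proper epimorphisms between the coordinate groups, commuting with the projections from $G[X]$.

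For $1\neq c\in H$, the {\em extension of the centralizer} $C_H(c)$ is the group
$$H(c,t)=\langle H,t\mid [C_H(c),t]=1\rangle.$$
An {\em iterated extension} of $G$ is the result of finitely many such steps. Limit groups are the finitely generated subgroups of iterated extensions of finitely generated free groups \cite{KM98}. The following description is due to Kharlampovich and Myasnikov, building on \cite{BMR,Groves}.

\begin{theorem}\cite{KM12}
\label{th:KM}
Let $G$ be a non-abelian torsion-free group that is hyperbolic relative to finitely generated abelian subgroups. A quotient of $G[X]$ is the coordinate group of an irreducible algebraic set if and only if it embeds into an iterated extension of $G$ by a map that is the identity on $G$.
\end{theorem}

\begin{example}
For a non-abelian free group $F$ and $1\neq c\in F$, the chain $F\supsetneq C_F(c)\supsetneq\{1\}$ corresponds to the epimorphisms $F*\langle t\rangle\to F(c,t)\to F$.
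\end{example}

\subsection{Hierarchies and weight}
\label{subs:weight}

Let $\C_0$ be the class of finitely generated free abelian groups. For $h>0$, let $\C_h$ be the class of CSA groups that are fundamental groups of finite graphs of groups in which
\begin{enumerate}
\item[(H1)] vertex groups belong to $\C_{h-1}$ and edge groups are cyclic, possibly trivial,
\item[(H2)] every non-cyclic abelian subgroup is conjugate into a vertex group.
\end{enumerate}
Then $\C_{h-1}\subseteq\C_h$, and we put $\C=\bigcup_h\C_h$. For $G\in\C$ let
$$a(G)=\sum_C(\rk C-1),$$
where $C$ runs through the conjugacy classes of maximal abelian subgroups of $G$.

Fix an integer $b\geqslant2$. The {\em weight} of $G\in\C$ is
$$w(G)=a(G)-b\chi(G).$$
Thus $w(1)=-b$ and $w(\Z^r)=r-1$ for $r\geqslant1$.

We shall use the following observation several times.
\begin{enumerate}
\item[($*$)] {\em Suppose that the fundamental group of a connected graph of abelian groups maps to a CSA group, and that every edge group has non-trivial image. Then the whole image is abelian.}
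\end{enumerate}
Indeed, the vertex groups along a maximal tree land in a single maximal abelian subgroup $C$. Each stable letter conjugates a non-trivial element of $C$ into $C$, so it lands in $C$ as well. This argument does not require the edge maps to be injective.

For a set $\Omega$, let $\Delta(\Omega)$ be the kernel of the augmentation map $\Q\Omega\to\Q$.

\begin{lemma}
\label{le:basic}
Let $G\in\C_h$.
\begin{enumerate}
\item[(i)] $G$ is torsion-free and has a finite classifying space. Its abelian subgroups are finitely generated, and its finitely generated subgroups belong to $\C_h$.
\item[(ii)] $a(G)-\chi(G)\leqslant b_1(G)-1$. If $G\neq1$ then $\chi(G)\leqslant0$, with equality only if $G$ is abelian. In particular, $G$ is locally indicable.
\item[(iii)] If $G\neq1$ and $h>0$, the vertex groups $G_v$ in the definition of $\C_h$ can be chosen non-trivial. Then $\sum_vw(G_v)\leqslant w(G)$ and $\sum_v(b_1(G_v)-1)\leqslant b_1(G)-1$.
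\item[(iv)] Let $D$ be a division ring containing $\Q G$. Let $\Omega$ be a non-empty $G$-set with abelian stabilizers and finitely many orbits, exactly $t$ of which are free. Then $\dim_D D\otimes_{\Q G}\Delta(\Omega)=t-\chi(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $h$, the case $h=0$ of (i)--(iii) being clear. A finitely generated subgroup inherits a finite graph of groups with cyclic edge groups, and hence with finitely generated vertex groups. This gives (i).

Let $G\neq1$. Trivial vertex groups are removed by contracting edges, or by writing a free group as a free product of cyclic groups. Let $e$ be the number of edges with trivial group. A non-cyclic abelian subgroup fixes exactly one vertex of the Bass--Serre tree, so $a(G)=\sum_va(G_v)$. Also
$$-\chi(G)=e-\sum_v\chi(G_v),\qquad b_1(G)-1\geqslant e+\sum_v(b_1(G_v)-1),$$
the latter by the Mayer--Vietoris sequence. If $\chi(G)=0$, then $e=0$ and all $G_v$ are abelian, so $G$ is abelian by ($*$). Now (ii) and (iii) follow.

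If $C\leqslant G$ is abelian and $1\neq c\in C$, then $c-1$ acts on $H_*(C;D)$ both invertibly and as zero. Hence $H_*(C;D)=0$. By induction and the Mayer--Vietoris sequence, $H_i(G;D)=0$ for $i\geqslant2$. The sequence $0\to\Delta(\Omega)\to\Q\Omega\to\Q\to0$ gives an exact sequence
$$0\to H_1(G;D)\to D\otimes_{\Q G}\Delta(\Omega)\to D^t\to H_0(G;D)\to0,$$
and (iv) follows.
\end{proof}

By (ii), a group $G\in\C$ with $b_1(G)\leqslant b$ satisfies
\begin{equation}
\label{eq:range}
a(G)<b,\qquad -b\leqslant w(G)\leqslant b(b-1),
\end{equation}
and it is non-abelian if and only if $w(G)\geqslant b$.

\subsection{Formal series}
\label{subs:series}

For a left-ordered group $G$, let $\Q((G))$ be the space of functions $G\to\Q$ with well-ordered support. It is a left $\Q G$-module. For $H\leqslant G$, let $\Q((H))$ be the subspace of series supported on $H$.

A locally indicable group has a Conradian left order \cite{RR}, and its rational group algebra has a Hughes-free division ring of fractions \cite{JZLA}. J.~Gr\"ater \cite{Grater} proved that this division ring acts on the formal series. We need these results only in the following form.

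\begin{theorem}\cite{RR,JZLA,Grater}
\label{th:series}
Let $G$ be locally indicable. There are a left order on $G$ and a division ring $D\supseteq\Q G$ such that the $\Q G$-module structure of $\Q((G))$ extends to a $D$-module structure.
\end{theorem}

In particular $1-c$ is invertible on $\Q((G))$ for $c\neq1$. Moreover,
\begin{equation}
\label{eq:support}
\supp\big((1-c)^{-1}y\big)\subseteq\langle c\rangle\cdot\supp y.
\end{equation}
Indeed, $(1-c)^{-1}y$ is constant on every orbit $\{c^kg\}$ that misses $\supp y$. Such an orbit is not well-ordered, so the constant is zero.

Finally, let $M=\bigoplus_vM_v$ be a $\Q G$-module whose summands are permuted by $G$, and let $H$ be the stabilizer of an index $v_0$. A $\Q H$-homomorphism $f:M_{v_0}\to\Q((H))$ {\em induces} the $\Q G$-homomorphism
$$\tilde f:M\to\Q((G)),\qquad\tilde f(\xi)=\sum_{gH\in G/H}g\,f(g^{-1}\xi_{gv_0}).$$
The term indexed by $gH$ is supported on $gH$, so different terms do not cancel.

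\section{Folded splittings}
\label{se:splittings}

\subsection{Definition and first properties}
\label{subs:folded}

By a {\em splitting} we mean a finite connected bipartite graph of groups $\Gamma$ with vertex set $V\sqcup A$. The groups $\Gamma_v$, $v\in V$, belong to $\C$ and are called the {\em $V$-groups}. The groups $\Gamma_z$, $z\in A$, belong to $\C_0$. A vertex or edge is {\em trivial} if its group is trivial. Subdividing the edges turns any finite graph of groups in $\C$ with abelian edge groups into a splitting. The {\em defect} of $\Gamma$ is
$$\delta(\Gamma)=\sum_{z\in A}w(\Gamma_z)-\sum_ew(\Gamma_e).$$

We call $\Gamma$ {\em folded} if, for every $v\in V$, the groups of the non-trivial edges at $v$ are pairwise non-conjugate maximal abelian subgroups of $\Gamma_v$. Splittings of this shape are familiar from trees of cylinders \cite{GL}.

\begin{lemma}
\label{le:folded}
Let $\Gamma$ be a folded splitting with $V$-groups in $\C_h$. Let $G=\pi_1\Gamma$, and let $T$ be the Bass--Serre tree.
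\begin{enumerate}
\item[(i)] The fixed set of a non-trivial element has diameter at most $2$ and contains at most one $A$-vertex. A maximal abelian subgroup of $G$ is the stabilizer of an $A$-vertex, or a maximal abelian subgroup of the stabilizer of a $V$-vertex that fixes no edge, or a cyclic group generated by a hyperbolic element. The axes of two distinct subgroups of the last kind have bounded intersection.
\item[(ii)] $G\in\C_{h+1}$ and $w(G)=\delta(\Gamma)+\sum_{v\in V}w(\Gamma_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The stabilizers of two distinct edges at a $V$-vertex of $T$ meet trivially. So the fixed set of an element $g\neq1$ is empty, or is a single $V$-vertex, or contains an $A$-vertex $z$ and lies in its star. In the last case $C_G(g)$ is the stabilizer of $z$, which is abelian and malnormal. In the second case $C_G(g)$ is a maximal abelian subgroup of the vertex stabilizer. None of its non-trivial elements fixes an edge, so it is malnormal in $G$.

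The group $G$ is torsion-free and no non-trivial element fixes a ray. Hence the stabilizer of an axis is infinite cyclic. Also, two hyperbolic elements whose axes share a ray have a common non-trivial power, and so have the same axis. Thus centralizers of hyperbolic elements are cyclic and malnormal. This proves (i) and shows that $G$ is CSA. By (i), the invariant $a$ is the sum of its values on the vertex groups minus the sum of its values on the edge groups. The same holds for $\chi$, which gives the formula for $w(G)$.

To see that $G\in\C_{h+1}$, contract the edges with non-cyclic group. It suffices to prove the following claim. {\em Let $K$ be a CSA group with a finite graph of groups satisfying {\rm(H2)}, whose vertex groups are in $\C_h$ and whose edge groups are non-cyclic abelian. Then $K\in\C_h$.}

For $h=0$ this follows from ($*$). For $h>0$, refine every vertex by the graph of groups which shows that its group is in $\C_h$. This is possible because the old edge groups are elliptic there, by (H2). Every non-cyclic abelian subgroup is elliptic in the refinement. Now contract the old edges. The remaining edge groups are cyclic, and the new vertex groups satisfy the hypothesis of the claim for $h-1$.
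\end{proof}

\subsection{Pushing a splitting forward}
\label{subs:push}

\begin{lemma}
\label{le:push}
Let $\Gamma$ be a splitting and $\phi:\pi_1\Gamma\to G$ a homomorphism to a torsion-free CSA group, with $\phi(\Gamma_v)\in\C$ for all $v\in V$.
\begin{enumerate}
\item[(a)] $\phi$ factors through an epimorphism $\pi_1\Gamma\to\pi_1\Gamma'$, where $\Gamma'$ is a folded splitting whose $V$-groups are the subgroups $\phi(\Gamma_v)$ of $G$, and $\delta(\Gamma')\geqslant\delta(\Gamma)$. The trivial edges of $\Gamma'$ correspond bijectively to the edges of $\Gamma$ killed by $\phi$. Each trivial $A$-vertex of $\Gamma'$ comes from a single $A$-vertex of $\Gamma$, which has the same edges and is killed by $\phi$.
\item[(b)] Suppose that $\delta(\Gamma')=\delta(\Gamma)$, and that each map $\Gamma_v\to\phi(\Gamma_v)$ factors through an epimorphism $\Gamma_v\to P_v$ with $P_v\in\C$. Then $\phi$ factors through an epimorphism $\pi_1\Gamma\to\pi_1\Gamma''$, where $\Gamma''$ is a folded splitting with $V$-groups $P_v$, and $\delta(\Gamma'')\geqslant\delta(\Gamma)$.
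\end{enumerate}
\end{lemma}
\begin{proof}
We first describe a construction that starts from any epimorphisms $\psi_v:\Gamma_v\to P_v$, $P_v\in\C$, through which the restrictions of $\phi$ factor.

Form a graph of abelian groups $Y$, in which the edge maps need not be injective. Its vertices are the $A$-vertices of $\Gamma$ and the following {\em new} vertices, each carrying a group $C$.
\begin{itemize}
\item For each $v\in V$, take one new vertex for every conjugacy class of maximal abelian subgroups of $P_v$ in which some member contains a non-trivial group $\psi_v(\Gamma_e)$. It carries a representative $C$ of the class.
\item Take one new vertex, carrying $C=1$, for every edge $e$ with $\psi_v(\Gamma_e)=1$.
\end{itemize}
The edges of $Y$ are the edges of $\Gamma$ with their groups. The $V$-end of each edge is reattached to the corresponding new vertex, by means of $\psi_v$ followed by a conjugation in $P_v$. Note that a new vertex with $C=1$ is a leaf of $Y$.

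Next, add the vertices $v\in V$ with groups $P_v$, and join each new vertex to its $v$ by an edge with group $C$. Contracting these edges gives back $\Gamma$, with $\Gamma_v$ replaced by $P_v$. So the fundamental group of the enlarged graph is a quotient of $\pi_1\Gamma$ through which $\phi$ factors. Finally, replace each component $K$ of $Y$ by one $A$-vertex carrying $A_K=H_1(\pi_1K)/\text{torsion}$. The result $\Gamma[\psi]$ is a folded splitting, and $\phi$ factors through the epimorphism $\pi_1\Gamma\to\pi_1\Gamma[\psi]$, provided that
\begin{enumerate}
\item[(P1)] the image of $\pi_1K$ in $G$ is abelian for every component $K$,
\item[(P2)] the group $C$ at each new vertex embeds into the corresponding $A_K$.
\end{enumerate}

Assume (P1) and (P2), and let us compute the defect. Let
$$\mu_\psi:\bigoplus_e\Gamma_e\otimes\Q\to\bigoplus_{x\in Y}Y_x\otimes\Q$$
be the difference of the two edge maps. By the Mayer--Vietoris sequence,
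$$\sum_K(\rk A_K-1)=\sum_{x\in Y}(\rk Y_x-1)-\sum_e(\rk\Gamma_e-1)+\dim\ker\mu_\psi.$$
The weight of $C\in\C_0$ is $\rk C-1$, lowered by $b-1$ if $C=1$. Therefore
\begin{equation}
\label{eq:defect}
\delta(\Gamma[\psi])=\delta(\Gamma)+\dim\ker\mu_\psi+(b-1)(d-d'),
\end{equation}
where $d$ is the number of non-trivial edges killed by $\psi$, and $d'$ is the number of components $K$ that contain a non-trivial $A$-vertex but have $A_K=1$.

If $A_K=1$, then by (P2) all new vertices of $K$ are trivial, so $K$ is a star centered at one $A$-vertex. If this vertex is non-trivial, then one of its edges is non-trivial and is killed by $\psi$. Hence $d\geqslant d'$ and $\delta(\Gamma[\psi])\geqslant\delta(\Gamma)$. Call an $A$-vertex {\em idle} if it is killed by $\phi$ and has exactly one non-trivial edge. If $d=d'$, then every non-trivial edge killed by $\psi$ ends in an idle vertex.

\smallskip

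(a) Take $P_v=\phi(\Gamma_v)$ and $\psi_v=\phi$. Removing the trivial new vertices does not change the image of $\pi_1K$ in $G$, and every remaining edge group has non-trivial image. So (P1) follows from ($*$). Each $C$ embeds into $G$, and this embedding factors through $A_K$, which gives (P2). Thus $\Gamma'=\Gamma[\phi]$ has all the stated properties.

\smallskip

(b) By (\ref{eq:defect}), the map $\mu_\phi$ is injective, and every non-trivial edge killed by $\phi$ ends in an idle vertex. Apply the construction to the given maps $\psi_v$.

An idle vertex, together with the leaves at the ends of its trivial edges, forms a subtree of $Y$. This subtree is killed by $\phi$ and is attached to the rest of $Y$ along one edge. Remove all these subtrees and all trivial new vertices. The image of $\pi_1K$ does not change, and every remaining edge group survives in $G$. So (P1) holds by ($*$).

For (P2), define a linear map $\pi$ from the target of $\mu_\psi$ to the target of $\mu_\phi$. It is the identity on the $A$-vertices. Let $C\leqslant P_v$ be the group at a new vertex. If some edge at this vertex survives in $G$, map $C$ to $\phi(\Gamma_v)$ and conjugate its image into the group at the corresponding new vertex for $\phi$. By malnormality, the result does not depend on the conjugator. If no edge survives, send $C$ to zero. Then $\pi\mu_\psi=\mu_\phi$.

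Suppose that $x\in C$ dies in $A_K$, so that $x=\mu_\psi(y)$ for some $y$. Then $\pi(x)=\mu_\phi(y)$ is supported on one new vertex, so it vanishes by (P2) for $\phi$. As $\mu_\phi$ is injective, $y=0$, and hence $x$ is trivial. Thus we may take $\Gamma''=\Gamma[\psi]$.
\end{proof}

\begin{corollary}
\label{co:refold}
If a torsion-free CSA group $G$ has a splitting, then it has a folded splitting with the same $V$-groups. Every finitely generated $\R^n$-free group belongs to $\C_{2n+1}$.
\end{corollary}
\begin{proof}
For the first statement apply Lemma \ref{le:push}(a) to the identity of $G$. Together with Lemma \ref{le:folded}, it shows that $G\in\C_{h+1}$ if the $V$-groups are in $\C_h$. Finitely generated free groups belong to $\C_1$, and a non-abelian torsion-free CSA closed surface group splits over $\Z$ with free vertex groups. The second statement now follows by induction from Theorem \ref{th:guirardel}, with one extra level at each step for the Grushko decomposition.
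\end{proof}

\subsection{A criterion for injectivity}
\label{subs:injective}

\begin{lemma}
\label{le:separate}
Let $G\in\C$ be ordered as in Theorem \ref{th:series}, and let $H\leqslant G$ be finitely generated. Let $\Omega$ be an $H$-set in which each stabilizer is trivial or maximal abelian in $H$, and no two points have the same non-trivial stabilizer. Then for every $0\neq\xi\in\Delta(\Omega)$ there is a $\Q H$-homomorphism $f:\Delta(\Omega)\to\Q((H))$ with $f(\xi)\neq0$.
\end{lemma}
\begin{proof}
If $\xi$ involves a point of a free orbit, project $\Q\Omega$ onto the span of that orbit, which is a copy of $\Q H$. So assume that $\xi=\sum_{i=1}^r\lambda_i\omega_i$ with all $\lambda_i\neq0$, where the $\omega_i$ have distinct non-trivial stabilizers $C_i$. Then $r\geqslant2$ and $H$ is non-abelian. We use induction on the least $h$ with $H\in\C_h$.

Consider an affine action $x\mapsto gx+d(g)$ of $H$ on $\Q((H))$. By (\ref{eq:support}), the operator $1-c$ is invertible on $\Q((H))$ for $1\neq c\in H$. So $c$ has a unique fixed point, and hence every maximal abelian subgroup $C$ has a unique fixed point $x_C$. There is then an equivariant map $\Omega\to\Q((H))$ with $\omega_i\mapsto x_{C_i}$, and it gives a $\Q H$-homomorphism on $\Delta(\Omega)$. So it suffices to find an affine action for which
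$$\sum_i\lambda_ix_{C_i}\neq0.$$

By Corollary \ref{co:refold}, $H$ has a folded splitting with $V$-groups in $\C_{h-1}$. Enlarge its Bass--Serre tree as follows. For each $V$-vertex $v$ and each maximal abelian subgroup of its stabilizer $H_v$ that fixes no edge, attach to $v$ a leaf with that stabilizer. Count these leaves among the $A$-vertices, and let $\A$ be the set of all $A$-vertices. By Lemma \ref{le:folded}, every elliptic maximal abelian subgroup of $H$ is the stabilizer of exactly one point of $\A$. Since the graph is a tree,
$$\Delta(\A)=\bigoplus_v\Delta(\Lk v),$$
where $v$ runs over the $V$-vertices and $\Lk v\subseteq\A$ is the set of neighbors of $v$. The induction hypothesis applies to the $H_v$-set $\Lk v$.

Given a $V$-vertex $v_0$ and a $\Q H_{v_0}$-homomorphism $f:\Delta(\Lk v_0)\to\Q((H_{v_0}))$, let $\tilde f:\Delta(\A)\to\Q((H))$ be the induced homomorphism. Fix $q_0\in\A$ and put $p(q)=\tilde f(q-q_0)$. Then $p$ is equivariant for the affine action with $d(g)=p(gq_0)$. In particular $x_C=p(q)$ if $C$ is the stabilizer of $q$. Each $p(q)$ is supported on finitely many cosets $gH_{v_0}$. It remains to choose $v_0$ and $f$.

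\smallskip

\noindent{\bf Case 1}. All $C_i$ are elliptic.

Let $C_i$ be the stabilizer of $q_i\in\A$, and let $\eta=\sum\lambda_iq_i\neq0$. Choose $v_0$ with $\eta_{v_0}\neq0$, and then $f$ with $f(\eta_{v_0})\neq0$. We get $\sum\lambda_ix_{C_i}=\tilde f(\eta)\neq0$.

\smallskip

\noindent{\bf Case 2}. Some $C_i$, say $C_1$, is hyperbolic.

For each hyperbolic $C_i=\langle c_i\rangle$ choose $q_i\in\A$ on its axis. Let $v_0$ be a $V$-vertex in the segment $[q_1,c_1q_1]$. The $v_0$-component of $c_1q_1-q_1$ is the difference of two distinct neighbors of $v_0$, so we can choose $f$ to be non-zero on it. For hyperbolic $C_i$ put
$$y_i=\tilde f(c_iq_i-q_i),\qquad z_i=x_{C_i}-p(q_i).$$
Since $c_i$ fixes $x_{C_i}$, we have $(1-c_i)z_i=y_i$. The series $y_i$ is supported on cosets $gH_{v_0}$ with $gv_0\in[q_i,c_iq_i]$. By (\ref{eq:support}), $z_i$ is supported on cosets $gH_{v_0}$ with $gv_0$ on the axis of $c_i$.

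Choose $g\in H_{v_0}$ with $y_1(g)\neq0$. For $k\neq0$ we have $c_1^kv_0\notin[q_1,c_1q_1]$, and so $y_1(c_1^kg)=0$. Thus $z_1(c_1^kg)$ has one value for all $k\geqslant0$ and a different value for all $k<0$. One of the two values is non-zero. On the other hand, when $|k|$ is large, the vertex $c_1^kv_0$ lies on none of the other axes, by Lemma \ref{le:folded}(i). For such $k$ the series $z_i$ with $i\neq1$ vanish at $c_1^kg$, and so do the finitely many series $p(q)$ that occur in $\sum\lambda_ix_{C_i}$. Hence this sum is non-zero at some $c_1^kg$.
\end{proof}

\begin{theorem}
\label{th:injective}
Let $\Gamma$ be a folded splitting, and let $G\in\C$ satisfy $b_1(G)\leqslant b$. Let $\phi:\pi_1\Gamma\to G$ be an epimorphism that is injective on the $V$-groups. Then $w(\pi_1\Gamma)\geqslant w(G)$, with equality only if $\phi$ is an isomorphism.
\end{theorem}
\begin{proof}
Replace the group at each $A$-vertex by its image in $G$. The splitting stays folded. By Lemma \ref{le:folded}(ii), the weight strictly decreases if any of these groups changes. So we may assume that $\phi$ is injective on all vertex groups, and that $\Gamma$ has at least one edge.

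The kernel $N$ of $\phi$ acts freely on the Bass--Serre tree $T$. So $N$ is the fundamental group of the connected graph $X=T/N$, on which $G$ acts. Let $\A$ be the set of $A$-vertices of $X$. For a $V$-vertex $v$ of $X$, let $E_v$ be the set of edges at $v$. Sending each edge to its $A$-end gives an exact sequence of $\Q G$-modules
$$0\to H_1(X;\Q)\to M\xrightarrow{\ \partial\ }\Delta(\A)\to0,\qquad M=\bigoplus_v\Delta(E_v).$$

Take $D$ as in Theorem \ref{th:series}. Let $t_A$ be the number of trivial $A$-vertices of $\Gamma$, and $t_v$ the number of trivial edges at $v\in V$. By Lemma \ref{le:basic}(iv),
\begin{gather*}
\dim_DD\otimes_{\Q G}M=\sum_{v\in V}(t_v-\chi(\Gamma_v))=t_A-\chi(\pi_1\Gamma),\\
\dim_DD\otimes_{\Q G}\Delta(\A)=t_A-\chi(G).
\end{gather*}
Hence $-\chi(\pi_1\Gamma)\geqslant-\chi(G)$. If this inequality is strict, then $w(\pi_1\Gamma)>w(G)$, because $a(G)<b$.

Otherwise $D\otimes\partial$ is an isomorphism. Then every $\Q G$-homomorphism from $M$ to the $D$-module $\Q((G))$ vanishes on $H_1(X;\Q)$. But $\Gamma$ is folded, so Lemma \ref{le:separate} applies to each set $E_v$. The homomorphisms induced from the summands $\Delta(E_v)$ therefore separate the elements of $M$. It follows that $H_1(X;\Q)=0$. So $X$ is a tree and $N=1$.
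\end{proof}

\section{Chains of epimorphisms}
\label{se:chains}

An epimorphism $G\to G'$ between groups in $\C$ is called {\em $s$-maximal} if $w(P)\leqslant w(G)$ whenever it factors through an epimorphism $G\to P$ with $P\in\C_s$. We first bound the length of a chain of maximal epimorphisms of constant weight. Then we reduce the general case to this one.

\subsection{Constant weight}
\label{subs:constant}

Call a folded splitting {\em reduced} if each $V$-group is non-abelian or trivial. Any folded splitting can be made reduced without changing its fundamental group or its non-abelian $V$-groups. Indeed, let $\Gamma_v\neq1$ be abelian. If there is a non-trivial edge $e$ at $v$, then it is unique and $\Gamma_e=\Gamma_v$, and we replace both groups by $1$. Otherwise we move $\Gamma_v$ to a new $A$-vertex, joined to $v$ by a trivial edge.

\begin{lemma}
\label{le:step}
Let $\phi:G\to G'$ be a proper $s$-maximal epimorphism between non-abelian groups in $\C_h$, where $s>h$, $b_1(G)\leqslant b$ and $w(G)=w(G')$. Let $\Gamma$ be a reduced splitting of $G$ with non-abelian $V$-groups $H_1,\ldots,H_r$, and put $H_i'=\phi(H_i)$.
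\begin{enumerate}
\item[(i)] $G'$ has a reduced splitting whose non-abelian $V$-groups are the non-abelian groups among the $H_i'$. Moreover, $\sum_iw(H'_i)\leqslant\sum_iw(H_i)$.
\item[(ii)] If equality holds in {\rm(i)}, then $w(H_i')=w(H_i)$ for all $i$, all the maps $H_i\to H_i'$ are $(s-1)$-maximal, and at least one of them is proper.
\item[(iii)] If some $H_i'$ is trivial, then $\sum_{H_i'\neq1}\chi(H_i')>\chi(G')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma'$ be given by Lemma \ref{le:push}(a). Then $\pi_1\Gamma'\in\C_{h+1}$, so $w(\pi_1\Gamma')\leqslant w(G)=w(G')$ by maximality. By Theorem \ref{th:injective}, the map $\pi_1\Gamma'\to G'$ is an isomorphism. Lemma \ref{le:folded}(ii) now gives
$$\sum_iw(H_i)-\sum_iw(H_i')=\delta(\Gamma')-\delta(\Gamma)\geqslant0.$$
Making $\Gamma'$ reduced, we obtain (i).

\smallskip

Suppose that equality holds, and that $H_i\to H_i'$ factors through an epimorphism $H_i\to P$ with $P\in\C_{s-1}$. Apply Lemma \ref{le:push}(b), with $P$ at the vertex of $H_i$ and the other $V$-groups unchanged. Then $\phi$ factors through an epimorphism onto a group in $\C_s$ of weight at least $w(G)+w(P)-w(H_i)$. Hence $w(P)\leqslant w(H_i)$, so $H_i\to H_i'$ is $(s-1)$-maximal. Taking $P=H_i'$ gives $w(H_i')\leqslant w(H_i)$ for each $i$, so all these are equalities. If all the maps $H_i\to H_i'$ were injective, then Theorem \ref{th:injective}, applied to $\Gamma$, would make $\phi$ an isomorphism. This proves (ii).

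\smallskip

Now let $H_1'=1$. Suppose that $\Gamma'$, before it is made reduced, has $t$ trivial vertices and $e$ trivial edges. Contracting all its non-trivial edges gives a connected graph with $e$ edges and $p+t$ vertices, where $p\geqslant1$. Therefore
$$\sum_{H_i'\neq1}\chi(H_i')-\chi(G')=e-t\geqslant p-1\geqslant0.$$
If (iii) fails, then $p=1$ and the contracted graph is a tree. So the vertex of $H_1'$ lies in a subtree of $\Gamma'$ that consists of trivial vertices and is joined to the rest by a single edge. By Lemma \ref{le:push}(a), this is a copy of a subtree of $\Gamma$ killed by $\phi$. Thus $G=G_1*_EK$, where $E$ is abelian, $K\supseteq H_1$ is finitely generated and non-abelian, and $\phi(K)=1$.

By Lemma \ref{le:basic}(ii), $b_1(K)\geqslant a(K)+2>\rk E$. So there is an epimorphism $K\to\Z$ that kills $E$. It follows that $\phi$ factors through an epimorphism $G\to G'*\Z$. The group $G'*\Z$ belongs to $\C_{h+1}$ and has weight $w(G')+b$, which contradicts maximality.
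\end{proof}

\begin{lemma}
\label{le:constant}
Let $h\geqslant1$ and $\omega\geqslant0$. Let $G_0\to\cdots\to G_N$ be proper $(\omega+2)h$-maximal epimorphisms between non-abelian groups in $\C_h$, all of weight $\omega$, with $b_1(G_0)\leqslant b$. Then $N+1\leqslant(b^4h)^\omega$.
\end{lemma}
\begin{proof}
For $0\leqslant k\leqslant h$, consider chains of proper $s$-maximal epimorphisms, where $s=(\omega+1)h+k$, between non-abelian groups in $\C_h$ that all have the same weight $\omega'\leqslant\omega$. Require also that $G_0\in\C_k$ and $b_1(G_0)\leqslant b$. Let $T(\omega,k)$ be the supremum of their lengths, or $0$ if there are no such chains. Thus $T(\omega,0)=T(0,k)=0$. We claim that for $\omega,k\geqslant1$
\begin{equation}
\label{eq:recursion}
T(\omega,k)\leqslant T(\omega,k-1)+b^3\big((b-1)T(\omega-1,h)+1\big).
\end{equation}
Summing over $k$ gives $T(\omega,h)+1\leqslant b^4h\,(T(\omega-1,h)+1)$, and the lemma follows.

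\smallskip

Take such a chain. By Lemma \ref{le:basic}(iii) and Corollary \ref{co:refold}, $G_0$ has a reduced splitting whose non-abelian $V$-groups $H_i$ belong to $\C_{k-1}$ and satisfy
\begin{equation}
\label{eq:sums}
\sum_iw(H_i)\leqslant\omega',\qquad\sum_i(b_1(H_i)-1)\leqslant b-1.
\end{equation}
Applying Lemma \ref{le:step}(i) repeatedly, we get a reduced splitting of every $G_j$. Let $r_j$ be the number of its non-abelian $V$-groups and $u_j$ the sum of their weights. These groups belong to $\C_h$ and are quotients of distinct $H_i$. So they still satisfy the second inequality in (\ref{eq:sums}). By Lemma \ref{le:basic}(ii), we have $r_j\leqslant b-1$, and the sum of their invariants $a$ is less than $b$.

Call a step of the chain {\em regular} if equality holds in Lemma \ref{le:step}(i), and {\em special} otherwise. A regular step preserves the weight of each $V$-group, so it preserves the pair $(r_j,u_j)$. For a special step there are two possibilities.
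\begin{itemize}
\item No non-abelian $V$-group has trivial image. Non-trivial groups have non-negative weight, so $u_{j+1}<u_j$. Also $r_{j+1}\leqslant r_j$.
\item Some non-abelian $V$-group has trivial image. Then $r_{j+1}<r_j$, and Lemma \ref{le:step}(iii) gives $u_{j+1}\leqslant b(-\chi(G_{j+1})-1)+(b-1)<\omega'$.
\end{itemize}
Hence $u_j\leqslant\omega'\leqslant b(b-1)$ for all $j$, and $u_j<\omega'$ after the first special step. The pair $(r_j,u_j)$ decreases lexicographically at each special step. So there are fewer than $b^3$ special steps, and they cut the chain into at most $b^3$ runs of regular steps.

Consider one run. By Lemma \ref{le:step}(ii), each non-abelian $V$-group gives a chain of $(s-1)$-maximal epimorphisms of constant weight, and every step of the run is proper in at least one of these chains. Note that $s-1\geqslant(\omega+1)h$. So if all these groups have weight less than $\omega'$, then after deleting isomorphisms each of their chains has length at most $T(\omega-1,h)$. The run then has length at most $(b-1)T(\omega-1,h)$.

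A $V$-group of weight $\omega'$ can occur only in the run that starts at $G_0$, and it is then the only non-abelian $V$-group. Its chain starts in $\C_{k-1}$, so this run has length at most $T(\omega,k-1)$. This proves (\ref{eq:recursion}).
\end{proof}

\subsection{General case}
\label{subs:general}

\begin{theorem}
\label{th:chains}
Let $h\geqslant1$ and $b\geqslant2$. If $G_0\to G_1\to\cdots\to G_N$ are proper epimorphisms of groups in $\C_h$ and $b_1(G_0)\leqslant b$, then
$$N\leqslant b^{3b^6}h^{b^4}+b.$$
\end{theorem}
\begin{proof}
The abelian members form a final segment of the chain, and there are at most $b+1$ of them. Discard them, and let $L$ be the number of remaining members. Put
$$h_\omega=b^{2\omega}h,\qquad B=\big(b^{2b^2+4}h\big)^{b^2}.$$

Let $0\leqslant\omega\leqslant b(b-1)$. Suppose that we have a chain of proper epimorphisms between non-abelian groups in $\C_{h_\omega}$, all with $b_1\leqslant b$ and weight at least $\omega$. The original chain is of this kind for $\omega=0$. We have $(\omega+2)h_\omega\leqslant h_{\omega+1}$ and $(b^4h_\omega)^\omega<B$. So by Lemma \ref{le:constant}, in any block of $B$ consecutive members, either some member has weight greater than $\omega$ or some step is not $h_{\omega+1}$-maximal. In both cases there is a group $P\in\C_{h_{\omega+1}}$ with $w(P)\geqslant\omega+1$ through which the map from the first member of the block to the last factors as a product of two epimorphisms.

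Cut the chain into disjoint blocks of $B$ members, ignoring the remainder, and choose one such $P$ in each block. Consecutive blocks are separated by a proper epimorphism. So the chosen groups form a chain of the same kind for $\omega+1$. If the old chain had $\ell$ members, the new one has $\lfloor\ell/B\rfloor$.

By (\ref{eq:range}), no member is left after $b(b-1)+1\leqslant b^2$ rounds. Therefore $L<B^{b^2}\leqslant b^{3b^6}h^{b^4}$.
\end{proof}

Combining this with Corollary \ref{co:refold}, we get the following.

\begin{corollary}
\label{co:Rn}
Let $G_0\to G_1\to\cdots\to G_N$ be proper epimorphisms of finitely generated $\R^n$-free groups, and let $b\geqslant\max\{2,b_1(G_0)\}$. Then $N\leqslant b^{3b^6}(2n+1)^{b^4}+b$.
\end{corollary}

\section{Dimension of affine spaces}
\label{se:dimension}

For $G\in\C$, the group $G(c,t)$ has a folded splitting with one edge. Its $V$-group is $G$ and its other vertex group is $C_G(c)\times\langle t\rangle$. By Lemma \ref{le:folded}, all iterated extensions of $G$ therefore belong to $\C$. To apply Theorem \ref{th:chains} to coordinate groups, we need a bound on $h$ that does not depend on the number of extensions.

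\begin{lemma}
\label{le:height}
Let $G\in\C_h$, and let $L$ be a finitely generated subgroup of an iterated extension of $G$, with $b_1(L)\leqslant b$. Then $L\in\C_{h+b^2}$.
\end{lemma}
\begin{proof}
Let $G=G_0<G_1<\cdots<G_k$ be extensions of centralizers with $L\leqslant G_k$. Killing the stable letters gives retractions $G_{i+1}\to G_i$. Let $L_i$ be the image of $L$ in $G_i$. Then $L_k=L$ and $L_0\in\C_h$.

The group $L_{i+1}$ acts on the Bass--Serre tree of the one-edge splitting of $G_{i+1}$. The edge stabilizers are finitely generated, so $L_{i+1}$ inherits a splitting, whose $V$-groups lie in conjugates of $G_i$. By Corollary \ref{co:refold} we may take it to be folded. The epimorphism $L_{i+1}\to L_i$ is injective on the $V$-groups. So if $L_i\in\C_j$, then $L_{i+1}\in\C_{j+1}$ by Lemma \ref{le:folded}. Moreover, by Theorem \ref{th:injective}, either $L_{i+1}\to L_i$ is an isomorphism or $w(L_{i+1})>w(L_i)$. By (\ref{eq:range}), the second alternative occurs at most $b^2$ times.
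\end{proof}

For the lower bound, let $\mathcal L(G)$ be the class of finitely generated groups that contain $G$ and embed into an iterated extension of $G$ by a map that is the identity on $G$.

\begin{lemma}
\label{le:double}
Let $G\in\C$ be non-abelian and let $H\in\mathcal L(G)$.
\begin{enumerate}
\item[(i)] For every $1\neq c\in H$, the groups $H(c,t)$ and $H*\langle t\rangle$ belong to $\mathcal L(G)$.
\item[(ii)] The kernel of a proper epimorphism from $H$ to a torsion-free group contains $C_H(c)$ for some $c\neq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) If $H\leqslant K$, where $K$ is an iterated extension of $G$, then $H(c,t)$ embeds into $K(c,t)$ by Britton's Lemma.

Let $C=C_H(c)$ and choose $g\in H-C$. We claim that $t\mapsto sgsgs$ embeds $H*\langle t\rangle$ into $H(c,s)$. In the image of a reduced word, the only pinches are of the form $sxs^{-1}$ or $s^{-1}xs$ with $1\neq x\in C$, and they occur between consecutive letters $t^{\pm1}$. Once such a pinch is removed, the middle letters $s^{\pm1}$ of these two images are separated by $g^{\pm1}xg^{\mp1}$. This element is not in $C$, by malnormality. So all middle letters survive, and the claim follows from Britton's Lemma.

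(ii) Let $h$ be least with $H\in\C_h$, and take a folded splitting of $H$ with $V$-groups in $\C_{h-1}$. Then $H$ fixes no vertex of the tree, so it contains a hyperbolic element $g$. Let $x\neq1$ lie in the kernel. If $x$ is elliptic, its fixed set is bounded. So for large $k$ it is disjoint from the fixed set of $g^kxg^{-k}$, and $xg^kxg^{-k}$ is hyperbolic. In either case the kernel contains a hyperbolic element $c$. By Lemma \ref{le:folded}(i), $C_H(c)$ is cyclic. It lies in the kernel because the target is torsion-free.
\end{proof}

\begin{theorem}
\label{th:dimension}
Let $G$ be a finitely generated non-abelian $\R^n$-free group. There is a constant $C=C(G)$ such that for all $m\geqslant1$
$$2^{m+1}-2\ \leqslant\ \dim G^m\ \leqslant\ (m+1)^{Cm^6}.$$
\end{theorem}
\begin{proof}
By Theorems \ref{th:guirardel} and \ref{th:KM}, the coordinate groups of irreducible algebraic sets in $G^m$ are exactly the quotients of $G[X]$ that belong to $\mathcal L(G)$. Their first Betti numbers are at most $b=m+b_1(G)$. By Corollary \ref{co:refold} and Lemma \ref{le:height}, they belong to $\C_h$ with $h=2n+1+b^2$. The upper bound now follows from Theorem \ref{th:chains}.

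For the lower bound, let $H_0\to H_1\to\cdots\to H_N=G$ be a chain of proper epimorphisms of such coordinate groups in $m$ unknowns. By Lemma \ref{le:double}(ii), for each $i<N$ there is $1\neq c_i\in H_i$ whose centralizer dies in $H_{i+1}$. Let $c_N$ be any non-trivial element of $G$. With one more unknown $t$ we obtain the chain
\begin{multline*}
H_0*\langle t\rangle\to H_0(c_0,t)\to H_1*\langle t\rangle\to H_1(c_1,t)\to\cdots\\
\cdots\to H_N*\langle t\rangle\to H_N(c_N,t)\to G.
\end{multline*}
The map $H_i(c_i,t)\to H_{i+1}*\langle t\rangle$ is well defined because $C_{H_i}(c_i)$ dies, and it is not injective on $H_i$. The map $H_i*\langle t\rangle\to H_i(c_i,t)$ kills $[c_i,t]$, and the last map kills $t$. So all these epimorphisms are proper. All the groups belong to $\mathcal L(G)$ by Lemma \ref{le:double}(i). The new chain has length $2N+2$. Starting from $N=0$ for $m=0$, we reach length $2^{m+1}-2$ in $m$ unknowns.
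\end{proof}

The proof applies to every non-abelian group in $\C$ that satisfies the hypothesis of Theorem \ref{th:KM}. This includes, for example, all non-cyclic hyperbolic fundamental groups of finite graphs of finitely generated free groups with cyclic edge groups.

\begin{corollary}
\label{co:limit}
For $b\geqslant2$, the maximal length of a chain of proper epimorphisms of $b$-generated limit groups lies between $2^{b-1}+1$ and $b^{4b^6}$.
\end{corollary}
\begin{proof}
By Lemma \ref{le:height}, these groups belong to $\C_{1+b^2}$, so Theorem \ref{th:chains} gives the upper bound. For the lower bound, take the chain constructed in Theorem \ref{th:dimension} for $G=F_2$ and $m=b-2$, and continue it by $F_2\to\Z^2\to\Z\to1$.
\end{proof}

\end{document}
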